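\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm d}
\newcommand{\good}{\widetilde\Omega}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The $L^{3/2}$ synchronization time of the periodic inviscid\\ Burgers equation with Poisson forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
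We consider the inviscid Burgers equation with Poisson forcing on a circle of length $L$. We prove that all solutions with the same mean $\theta$ become identical after time $L^{3/2+o(1)}$, and that the total variation mixing time has the same order. The upper bound holds simultaneously for all $\theta$ in a stretched-exponentially large range. At later times the height diffuses with coefficient $L^{-1/2+o(1)}$, and the global shock with coefficient $L^{1/2+o(1)}$. These are the exponents predicted by the Kardar--Parisi--Zhang theory. The proof uses neither exact solvability nor a description of the invariant measure. In contrast, synchronization for every real $\theta$ at once takes time $e^{\Theta(L^3)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\TT_L=\RR/L\mathbb Z$, and let $\mu$ be a Poisson point process of unit intensity on $\RR\times\TT_L$, regarded as a sum of unit masses. Its atoms are called \emph{forcing points}. Our subject is the equation
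\begin{equation}\label{eq:burgers}
\partial_tu+\partial_x\Big(\frac12u^2+\mu\Big)=0,\qquad \frac1L\int_{\TT_L}u(t,x)\,\dif x=\theta .
\end{equation}
Entropy solutions are defined variationally. The \emph{value} of a path $X\in H^1([s,t];\TT_L)$ is the negative of its action,
\[
\cV_\theta[X]=\mu\big(\{(r,X(r)):s<r<t\}\big)-\frac12\int_s^t(X'(r)-\theta)^2\,\dif r .
\]
Let $G_\theta(s,y;t,x)$ be the largest value of a path from $(s,y)$ to $(t,x)$. A path that attains it is a \emph{minimizer} (of the action). For a continuous function $h_0$ on $\TT_L$, the \emph{height} and the solution of \eqref{eq:burgers} are
\[
h(t,x)=\max_y\,[h_0(y)+G_\theta(0,y;t,x)],\qquad u=\theta-\partial_xh .
\]

Randomly forced Burgers equations on a circle forget their initial data. This ``one force--one solution'' principle was proved in \cite{EKMS} for spatially smooth forcing and in \cite{Bak} for Poisson forcing. Dunlap \cite{Dun} constructed the global solutions of \eqref{eq:burgers} for all $\theta$ at once, together with their \emph{global shocks}. A global shock is a point from which two minimizers run backward in time and rejoin after enclosing the circle. He showed that the solution depends on $\theta$ only through the motion of this shock.

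In \cite{Bak,Dun}, memory is lost at \emph{small-noise zones}, which are long time intervals containing a single forcing point. On $\TT_L$ such an interval must have length of order $L^2$, so one waits a time $e^{\Theta(L^3)}$ to see it. A very different answer is expected. Equation \eqref{eq:burgers} should belong to the Kardar--Parisi--Zhang class \cite{KPZ,BCK,BK18}, whose dynamic exponent is $3/2$. In the picture of Bec and Khanin \cite{BecK}, shocks of age $T$ have density $T^{-2/3}$, so a single global shock should emerge at time $L^{3/2}$.

This time scale is well understood in solvable models. For the totally asymmetric exclusion process on a ring, it governs the spectral gap \cite{GS}, the diffusion constant of the current \cite{DEM}, the height distribution \cite{BL} and the mixing time \cite{SS}. The periodic scaling limit is constructed in \cite{ACS}. For the KPZ equation with space-time white noise, the height variance and the winding of the polymer on large circles are studied in \cite{DGK,GK}. All of these works use exact formulas or an explicit invariant measure. Neither is known for \eqref{eq:burgers}, and we are not aware of an earlier proof of the $L^{3/2}$ relaxation time for a model that lacks both.

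\subsection{Main results}

\begin{defn}
The \emph{synchronization time} $\tau_\theta$ is the infimum of the times $T>0$ at which $u(T,\cdot)$ is the same for all $h_0$. We let $d_\theta(T)$ be the supremum over $h_0$ of the total variation distance between the law of $u(T,\cdot)$ and the invariant measure with mean $\theta$.
\end{defn}

Our main theorem identifies the dynamic exponent.

\begin{thm}\label{thm:sync}
For every $\eps\in(0,1/2)$ there is a $\delta>0$ such that the following hold for all large $L$.
\begin{enumerate}
\item With probability at least $1-e^{-L^\delta}$, we have $\tau_\theta\le L^{3/2+\eps}$ for all $|\theta|\le e^{L^\delta}$.
\item For each $\theta$, we have $\PP(\tau_\theta\ge L^{3/2-\eps})\ge1-L^{-1/\eps}$.
\item For each $\theta$, we have $d_\theta(L^{3/2-\eps})\ge1-L^{-1/\eps}$ and $d_\theta(L^{3/2+\eps})\le e^{-L^\delta}$.
\end{enumerate}
\end{thm}

By rescaling, on the unit circle with forcing of intensity $\lambda\to\infty$ the synchronization time is $\lambda^{-1/6+o(1)}$.

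The second theorem describes the motion after synchronization. For fixed $\theta$ there is almost surely one global shock at each time, and it moves continuously \cite[Theorems 1.7 and 1.8]{Dun}. Let $\mathsf s(\theta,t)$ be a continuous lift of its position to $\RR$.

\begin{thm}\label{thm:diff}
For every $\eps>0$, all large $L$, all $T\ge L^{3/2+\eps}$, and all deterministic $\theta$, $x$ and $h_0$,
\begin{gather}
L^{-1/2-\eps}\le\frac{\Var h(T,x)}{T}\le L^{-1/2+\eps},\label{eq:hdiff}\\
L^{1/2-\eps}\le\frac{\Var(\mathsf s(\theta,T)-\mathsf s(\theta,0))}{T}\le L^{1/2+\eps}.\label{eq:sdiff}
\end{gather}
\end{thm}

Some restriction on $\theta$ is necessary in Theorem~\ref{thm:sync}(1). If every real $\theta$ is to be treated at once, as in \cite{Dun}, then small-noise zones give the correct order.

\begin{thm}\label{thm:all}
There is a $c>0$ such that $e^{cL^3}\le\sup_{\theta\in\RR}\tau_\theta\le e^{5L^3}$ with probability tending to $1$ as $L\to\infty$.
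\end{thm}

We do not remove the factors $L^{o(1)}$, and we do not identify limiting distributions.

The main difficulty is the upper bound on $\tau_\theta$. The spatial oscillation of the height is at most about $L^{1/2}$. If solutions have not synchronized by time $T$, there are therefore two disjoint paths whose values are within about $L^{1/2}$ of the optimum. If this is very likely, then the van den Berg--Kesten inequality forces the optimal value to be concentrated on the scale $L^{1/2}$. So we must show that its fluctuations are larger than this when $T\gg L^{3/2}$. The usual method of adding extra forcing points, as in \cite{Cha}, works only for $T\gg L^2$. We show instead that each time interval of length $L^{3/2}$ contributes $L^{1-o(1)}$ to the variance. There are three steps.

First, translation invariance gives an integration by parts formula whose terms are located at the points where two minimizers separate. It shows that optimal paths have few close competitors. The error term is controlled by the probability that the global shock lies in a given arc. Second, if resampling a time interval had little effect on the optimal value, then shearing that interval would produce many close competitors. Third, a correlation inequality converts the effect of resampling into a lower bound on the variance.

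Several of these ideas have precedents. Our integration by parts formula is a microscopic counterpart of an identity of Gu, Quastel and Xian \cite{GQX}, which expresses the derivative of the height covariance in the directed landscape as a coalescence probability. The principle that large fluctuations force optimal paths to meet appears as a heuristic in \cite[Section 2]{BK18}, and is used for planar first-passage percolation in \cite{DEP}. Shearing the noise goes back to \cite{SVBO}. The third step adapts a device of Newman \cite{New} for associated random variables.

\subsection{Organization of the paper}

Section~\ref{sec:reg} contains notation and local estimates. Section~\ref{sec:fork} develops the integration by parts formula, which we use in Section~\ref{sec:upper} to bound fluctuations from above. Section~\ref{sec:bk} relates synchronization to concentration, and Section~\ref{sec:lower} bounds fluctuations from below. The proofs of the three theorems are completed in Section~\ref{sec:end}.

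\section{Regularity of minimizers}\label{sec:reg}

For any deterministic function $\phi$, the map $(s,y)\mapsto(s,y+\phi(s))$ preserves the law of $\mu$. Taking $\phi(s)=-\theta s$ reduces any statement about a single $\theta$ to the case $\theta=0$. We assume that $\theta=0$, and omit it from the notation, unless we say otherwise. We will also use the same variational problem on the line $\RR$, with $L$ remaining the large parameter. On the circle, $|x-y|$ denotes distance, and the \emph{displacement} of a path is $\int X'$.

An event holds \emph{with overwhelming probability} if, for every $\kappa$, it fails with probability at most $L^{-\kappa}$ for large $L$. We write $X\prec Y$ if, for every $\eps>0$, we have $|X|\le L^\eps Y$ with overwhelming probability. These statements are uniform in all other parameters.

We use the following facts about Poisson processes.
\begin{itemize}
\item \emph{Mecke's formula} \cite[Theorem 4.4]{LP}. The expected sum of a functional over $k$-tuples of distinct forcing points is the Lebesgue integral, over $k$-tuples, of its expectation with that tuple added to $\mu$.
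\item \emph{The Harris inequality} \cite[Theorem 20.4]{LP}. Increasing square-integrable functionals have nonnegative covariance.
\item \emph{The van den Berg--Kesten inequality} \cite{vdB}. For two increasing events depending on a bounded region, the probability that they are realized by disjoint sets of points is at most the product of their probabilities.
\end{itemize}

A minimizer is a broken line whose interior vertices are forcing points. The values of two different such lines, at least one of which has a forcing point as a vertex, differ by a nonconstant analytic function of the vertices. So ties of this kind have probability zero when each endpoint is deterministic or a forcing point. The same is true if the starting point is free, and if deterministic rewards are attached to finitely many endpoints. We refer to this as \emph{uniqueness}.

\begin{defn}\label{def:good}
Fix $\eps\in(0,1)$ and an integer $k_0$. Let $\good$ be the event that the following hold in the time range $[0,L^6]$.
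\begin{enumerate}
\item Each unit square at distance $\rho$ from the origin contains at most $\log^2(L+\rho)$ forcing points. On the circle we read $\rho=0$.
\item Each rectangle of duration $L^{-\eps}$ and width $1$, within distance $L^7$ of the origin, contains at most $k_0$ forcing points.
\end{enumerate}
\end{defn}

Given $\eps$ and $\kappa$, a union bound gives $\PP(\good^c)\le L^{-\kappa}$ if $k_0$ and then $L$ are large enough.

A path on $[0,t]$, with $t\le L^6$, is \emph{admissible} if its value is within $3$ of the optimum between its endpoints. On the circle we also require that $t\ge L$. On the line we require that $t\ge1$, $|X(0)|\le1$ and $|X(t)|\le2t$. Put $M=(\log L)^9$.

\begin{lem}\label{lem:energy}
Suppose that $\mu\in\good$ and that $X$ is admissible. On each time interval of length at most $1$, we have $\int(X')^2\le M$, and $X$ visits at most $M/2$ forcing points. In particular, for $\tau\le1$, the path moves by at most $\sqrt{M\tau}$ in time $\tau$, and its speed on a straight piece of duration $\tau$ is at most $\sqrt{M/\tau}$.
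\end{lem}

\begin{proof}
For an interval $I$ with $|I|\ge1$, let $v_I$ and $q_I^2$ be the averages of $X'$ and $(X')^2$ over $I$. During $I$ the path can be covered by $C|I|(1+q_I)$ unit squares. Comparison with a straight path gives $q^2\le C(1+q)\log^2(L(1+q))$ for $q=q_{[0,t]}$. Hence $q\le C\log^2L$, and $X$ stays within distance $L^7/2$ of the origin.

Comparing $X$ with the path obtained by straightening it on $I$, we get
\[
\frac1{|I|}\int_I(X'-v_I)^2\le C(1+q_I)\log^2L .
\]
So if $J\subset I$ and $|J|\ge|I|/2$, then $q_J\le q_I+C\sqrt{1+q_I}\,\log L$, and therefore $\sqrt{1+q_J}\le\sqrt{1+q_I}+C\log L$. Any unit interval is reached from $[0,t]$ in $C\log L$ such steps. This gives $q_J^2\le C\log^8L$ for $|J|=1$, and the other claims follow.
\end{proof}

\begin{rem}\label{rem:crude}
Let $\Xi\ge1$ be the smallest factor by which the bound in Definition~\ref{def:good}(1) must be multiplied in order to hold. It has bounded moments of all orders. The same proof bounds the range, energy and value of admissible paths by $(L\Xi)^C$. The speed on a straight piece of duration $\tau$ is then at most $(L\Xi)^C\tau^{-1/2}$, which is integrable in $\tau$. Thus the integrals in Section~\ref{sec:fork} converge absolutely and are bounded by a power of $L\Xi$. By the Cauchy--Schwarz inequality, their expectations on $\good^c$ can be made smaller than any prescribed negative power of $L$. Similarly, the bounds of Section~\ref{sec:upper} also hold in $L^2(\PP)$.
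\end{rem}

\section{Integration by parts at forks}\label{sec:fork}

In this section we work in one of two settings.
\begin{itemize}
\item \emph{The line.} Paths start at $(0,0)$ and end at a time $t\in[1,L^{3/2}]$. We put $\phi(s)=s/t$.
\item \emph{The circle.} Paths start anywhere at time $0$ and end at time $t=L^5$. We put $\phi(s)=1$.
\end{itemize}
A \emph{target} is a finite set of endpoints at time $t$, each carrying a deterministic reward. The \emph{point target} at $x$ has the single endpoint $x$, with reward $x^2/2t$ on the line and reward $0$ on the circle. On the line we use only point targets, with $0\le x\le t$.

For $p=(s,y)$, let $h(p)$ be the best value of a path from the start to $p$. For a target $i$, let $G_i(p)$ be the best value from $p$ to that target, and let $m_i$ be the best value from the start to the target. Both include the reward. Define
\[
\fd_i=m_i-h-G_i\ge0,\qquad A_i=(1-\fd_i)_+ .
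\]
We call $\fd_i(p)$ the \emph{deficit} of $p$. Adding a forcing point at $p$ raises $m_i$ by exactly $A_i(p)$. At a time that carries no forcing point, $h$ and $G_i$ are continuous and piecewise quadratic in $y$. Wherever it exists, $\partial_yG_i(p)$ is the initial velocity of every optimal path from $p$ to target $i$.

\subsection{The identity}

\begin{lem}\label{lem:ibp}
Let $0,1,2$ be targets, where $0$ is the point target at $x$, and put $\Delta=m_2-m_1$. Let $\psi$ be a smooth bounded function with bounded derivative or, on the line, a polynomial. Then
\begin{equation}\label{eq:ibp}
\EE[\psi(\Delta)\,\partial_xm_0]=\EE\iint\phi(s)\big[K_1\,\partial_y(G_0-G_1)+K_2\,\partial_y(G_2-G_0)\big]\,\dif y\,\dif s,
\end{equation}
where
\[
K_i=\int_0^{A_0}\psi'(Z_w)\mathbf 1\{w>\fd_i-\fd_0\}\,\dif w,\qquad Z_w=\Delta+(w+\fd_0-\fd_2)_+-(w+\fd_0-\fd_1)_+ .
\]
The set of $w$ contributing to $K_i$ has length $\min(A_0,A_i)$, and $|Z_w-\Delta|\le1$ on it.
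\end{lem}

\begin{proof}
If each forcing point $(s,y)$ is moved by $b\phi(s)$ and $x$ is moved by $b$, then $m_0$ does not change. So almost surely $\partial_xm_0=-\sum_p\phi(s_p)\,\partial_pm_0$, where $\partial_p$ differentiates in the spatial position of the forcing point $p=(s_p,y_p)$. By Mecke's formula, the left side of \eqref{eq:ibp} equals
\[
-\EE\iint\phi(s)\,\psi(\Delta+A_2-A_1)\,\partial_yA_0\,\dif y\,\dif s .
\]
Where $A_0>0$ we have $A_i=(A_0+\fd_0-\fd_i)_+$. This gives $Z_{A_0}=\Delta+A_2-A_1$, as well as the last assertion of the lemma. For fixed $s$, the function $y\mapsto\int_0^{A_0}\psi(Z_w)\,\dif w$ is Lipschitz, and it is periodic or compactly supported. Its derivative is
\[
\psi(\Delta+A_2-A_1)\,\partial_yA_0+K_1\,\partial_y(G_0-G_1)+K_2\,\partial_y(G_2-G_0).
\]
This integrates to zero, which proves \eqref{eq:ibp}.
\end{proof}

\subsection{The weight of a fork}

Fix targets $i$ and $j$ that are \emph{separated}, meaning that they lie in intervals or arcs at distance at least $1$ from each other. Put $D=G_j-G_i$. If the minimizers to the two targets share a forcing point, then by uniqueness they coincide up to the last such point and do not meet afterwards. We call that point the \emph{fork}. Let $\mathsf F^+_{ij}$ be the event that there is a fork and that the minimizer to $j$ leaves it with the larger velocity. Let $\mathsf F^-_{ij}$ be the corresponding event with the smaller velocity. Define
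\[
\cW^\pm_{ij}(k)=\iint\min(A_i,A_j)\,D^{2k}\,(\partial_yD)_\pm\,\dif y\,\dif s,\qquad \cW^\pm_{ij}=\cW^\pm_{ij}(0).
\]

\begin{prop}\label{prop:fork}
Fix $\eps,\kappa>0$ and an integer $k\ge0$, with $k=0$ on the circle. The following hold for large $L$, uniformly over separated targets.
\begin{enumerate}
\item $\EE\,\cW^\pm_{ij}(k)\le L^{\eps}\,\EE[(m_j-m_i)^{2k};\mathsf F^\pm_{ij}]+L^{-\kappa}$.
\item Outside an event of probability $L^{-\kappa}$, if there is a fork then $\cW^+_{ij}+\cW^-_{ij}\ge L^{-\eps}$.
\end{enumerate}
\end{prop}

The obstacle is that $\partial_yD$ can be very large just before a forcing point. The next lemma moves us slightly forward in time, into an empty region.

\begin{lem}\label{lem:forward}
Suppose that $\mu\in\good$, that $p=(s,y)$ is not a forcing point, and that $\fd_i(p),\fd_j(p)\le1$. Let $\gamma_i$ and $\gamma_j$ be optimal paths from $p$ to the targets. There is an interval $I\subset(s,s+L^{-\eps})$ of length at least $L^{-2\eps}$ such that, for $\tilde s\in I$,
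\begin{equation}\label{eq:sandwich}
D(\tilde s,\gamma_i(\tilde s))\le D(p)\le D(\tilde s,\gamma_j(\tilde s)).
\end{equation}
Moreover, each point $\tilde p=(\tilde s,\tilde y)$ on the short segment between $\gamma_i(\tilde s)$ and $\gamma_j(\tilde s)$ has the following properties.
\begin{enumerate}
\item Its deficits exceed those of $p$ by at most $O(1/M)$, and $|\partial_yD(\tilde p)|\le L^\eps$ if this derivative exists.
\item The rectangle $[\tilde s-L^{-\eps},\tilde s)\times[\tilde y-\frac12,\tilde y+\frac12]$ contains a set of area at least $L^{-2\eps}$ of points $p'$ such that, when $p'$ and $\tilde p$ are added to $\mu$, the minimizers to both targets pass through $\tilde p$.
\end{enumerate}
\end{lem}

\begin{proof}
Every path considered below has value within $3$ of the optimum for one of the targets, so Lemma~\ref{lem:energy} applies to it. In particular $t-s\ge1/(4M)$, because the targets are separated. We will often use that adding a tent function of height $H$, with sides of duration at least $\tau$, to a straight piece of a path costs at most $H^2/\tau$.

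By the pigeonhole principle there is an $\eta\in\{L^{-\eps}M^{-4l}:1\le l\le k_0+1\}$ such that the rectangle $(s+\eta,s+M^4\eta]\times[y-\frac12,y+\frac12]$ contains no forcing point. Our paths stay inside this rectangle throughout its time range. Let $I=[s+M^2\eta,s+2M^2\eta]$.

For the first inequality in \eqref{eq:sandwich}, note that
\[
G_i(p)=\cV[\gamma_i|_{[s,\tilde s]}]+G_i(\tilde s,\gamma_i(\tilde s)),
\]
and that the same relation holds with ``$\ge$'' if $G_i$ is replaced by $G_j$. The second inequality is symmetric.

The paths $\gamma_i$ and $\gamma_j$ are straight in the empty rectangle, with speeds $O(M^{-3/2}\eta^{-1/2})$. At time $\tilde s$ they are therefore within $O(\sqrt{M\eta})$ of $y$. A tent on $[s+\eta,s+3M^2\eta]$ makes either of them pass through $\tilde p$, at cost $O(1/M)$. An optimal path from $\tilde p$ is straight for at least time $\eta$, so its initial speed is at most $\sqrt{M/\eta}\le L^\eps/2$. This proves (1).

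For (2), take any $p'=(s',y')$ with $\eta\le\tilde s-s'\le2\eta$ and $|y'-\tilde y|\le\sqrt{\eta/M}$. The best old path through $\tilde p$ to target $i$ has value at least $m_i-1-O(1/M)$. It is straight on $[s+\eta,\tilde s]$, so at time $s'$ it is within $O(\sqrt{\eta/M})$ of $y'$. A tent on $[s'-\eta,\tilde s]$ makes it visit $p'$ at cost $O(1/M)$. Its new value exceeds $m_i$, so the new minimizer uses an added point.

Suppose that the new minimizer uses $p'$ but not $\tilde p$. Its old value is at least $m_i-1$, and it is straight on $[s',s+M^4\eta]$. So at time $\tilde s$ it is within $O(\sqrt{\eta/M})$ of $\tilde y$. A tent on $[s',\tilde s+\eta]$ then gains $1$ at cost $O(1/M)$, a contradiction. The same argument applies to $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fork}]
By Remark~\ref{rem:crude} we may work on $\good$. It suffices to prove both bounds with a fixed multiple of $\eps$ in place of $\eps$.

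\emph{Step 1.} Call a level $c$ \emph{regular} at time $s$ if, wherever $D(s,\cdot)=c$, both $G_i$ and $G_j$ are differentiable and $\partial_yD\ne0$. Almost every pair $(s,c)$ is regular.

A regular level is attained at most twice. Otherwise there would be four points, in linear or cyclic order, at which $D-c$ has alternating signs. Combine the two targets into one, lowering the rewards of $j$ by $c$. Optimal paths from the four points end alternately in $i$ and $j$. Paths that end in different targets cannot meet, since their starting points have opposite strict preferences. So the four endpoints occur in the same alternating order. This is impossible for separated targets.

\emph{Step 2.} We prove (1) with the sign $+$, the other sign being symmetric. Let $U$ be the set of points $\tilde p$ at which $0<\partial_yD\le L^\eps$ and Lemma~\ref{lem:forward}(2) holds. Let $S_c$ be the set of times at which $c$ is regular and is attained at a point with $\partial_yD>0$ and $\fd_i,\fd_j<1$. Let $\widetilde S_c$ be the set of times at which $c$ is attained in $U$.

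Suppose that $s\in S_c$, with corresponding point $p$. Then $\gamma_j$ leaves $p$ to the right of $\gamma_i$. It stays to the right, since if the paths met again we could exchange their initial parts and contradict differentiability at $p$. By \eqref{eq:sandwich}, at each time $\tilde s\in I$ at which $c$ is regular there is an upcrossing of $c$ between the two paths, and it belongs to $U$. Hence, for almost every $c$, we have $|\widetilde S_c\cap(s,s+1)|\ge L^{-2\eps}$ for all $s\in S_c$. Integrating over $s$ gives $|S_c|\le L^{2\eps}|\widetilde S_c|$. Using the coarea formula twice,
\begin{equation}\label{eq:coarea}
\cW^+_{ij}(k)\le2\int c^{2k}|S_c|\,\dif c\le2L^{2\eps}\int c^{2k}|\widetilde S_c|\,\dif c\le2L^{3\eps}\int_UD^{2k}.
\end{equation}

Now add a point $\tilde p\in U$ and one of the associated points $p'$ to $\mu$. Both minimizers pass through $\tilde p$ and continue along the old optimal paths from there. So $\mathsf F^+_{ij}$ occurs with fork $\tilde p$, and the new value of $m_j-m_i$ is $D(\tilde p)$. The new configuration determines $\tilde p$, and leaves at most $k_0+1$ choices for $p'$. Mecke's formula for pairs therefore gives
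\[
L^{-2\eps}\,\EE\Big[\int_UD^{2k};\good\Big]\le(k_0+1)\,\EE[(m_j-m_i)^{2k};\mathsf F^+_{ij}].
\]
Together with \eqref{eq:coarea}, this proves (1).

\emph{Step 3.} We prove (2). Along the minimizer $X$ to target $j$ we have $\fd_j=0$, and so $D=m_j-m_i+\fd_i$. The function
\[
s\mapsto\fd_i(s,X(s))=m_i-\cV[X|_{[0,s]}]-G_i(s,X(s))
\]
extends continuously across the forcing points on $X$. Indeed, at each of them $\cV$ jumps up by $1$ and $G_i$ jumps down by $1$. This function vanishes before the fork and tends to infinity as $s\uparrow t$. Thus almost every $c\in(m_j-m_i,m_j-m_i+\frac14)$ is the value of $D$ at a non-forcing point whose deficits are at most $\frac14$. By Lemma~\ref{lem:forward}, during a time interval of length $L^{-2\eps}$ the level $c$ is attained at a point where $\min(A_i,A_j)\ge\frac12$. The coarea formula gives $\cW^+_{ij}+\cW^-_{ij}\ge L^{-2\eps}/8$.
\end{proof}

\section{Upper bounds on fluctuations}\label{sec:upper}

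Before time $L^{3/2}$, minimizers should not notice that space is periodic. So we first prove auxiliary estimates on the line and then transfer them to the circle.

\subsection{The line}

Put $\widehat G_t(y,x)=G(0,y;t,x)+(x-y)^2/2t$. By shearing, the law of this random function is invariant under all translations of $(y,x)$. On $\good$ its oscillation over $[-1,1]^2$ is $O(M)$, as one sees by replacing the first and last units of time of a minimizer by straight segments. Thus union bounds over integer points give estimates that hold simultaneously on regions of polynomial size.

\begin{prop}\label{prop:line}
Suppose that $1\le t\le L^{3/2}$.
\begin{enumerate}
\item If $|x|\le t$, then $\widehat G_t(0,x)-\widehat G_t(0,0)\prec1+|x|^{1/2}$. The same holds in the first variable.
\item The minimizer $X$ from $(0,0)$ to $(t,0)$ satisfies $\max|X|\prec t^{2/3}$.
\item If $t\ge L$, then $\widehat G_t(0,0)-c_t\prec t^{1/3}$, where $c_t$ is a median of $\widehat G_t(0,0)$.
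\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta_x=\widehat G_t(0,x)-\widehat G_t(0,0)$ with $1\le x\le t$. In Lemma~\ref{lem:ibp}, let targets $0$ and $2$ both be the point target at $x$, and let target $1$ be the point target at $0$. Then $K_1=\min(A_0,A_1)\,\psi'(G_0-G_1)$, and the second term in \eqref{eq:ibp} vanishes. Taking $\psi(z)=z^{2k-1}$ and applying Proposition~\ref{prop:fork}(1), we obtain
\[
\frac{\dif}{\dif x}\EE\Delta_x^{2k}\le C_kL^\eps\,\EE\Delta_x^{2k-2}+1 .
\]
Since $\EE\Delta_1^{2k}\prec1$, induction on $k$ gives $\EE\Delta_x^{2k}\prec x^k$ for every $k$. This proves (1), by Markov's inequality and the reflection symmetries in space and time.

For (2), let $s\in[1,t-1]$ be an integer and put $z=X(s)$. Lemma~\ref{lem:energy} gives $|z|\prec\min(s,t-s)$. Passing through $(s,z)$ is at least as good as passing through $(s,0)$. Applying (1) on $[0,s]$ and on $[s,t]$, with the triangle inequality, we get $z^2/2t\prec1+|z|^{1/2}$. So $z\prec t^{2/3}$. Lemma~\ref{lem:energy} controls the remaining times.

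For (3), take $x=L^\eps t^{2/3}$ with $\eps$ small. By (1), $\widehat G_t(x,x)-\widehat G_t(0,0)\prec x^{1/2}$. By (2), with overwhelming probability these two variables equal the optima over two disjoint congruent strips. Those optima are independent and identically distributed, so (3) follows.
\end{proof}

\subsection{The circle}

On the circle, put
\[
G_T(y,x)=G(0,y;T,x),\qquad F_T=\max G_T,\qquad O_T=\max G_T-\min G_T .
\]

\begin{prop}\label{prop:short}
Fix $\eps>0$ and suppose that $L\le t\le L^{3/2-\eps}$. Simultaneously for all $x,x',y\in\TT_L$,
\begin{gather}
G_t(y,x)-c_t+|x-y|^2/2t\prec t^{1/3},\label{eq:parabola}\\
G_t(y,x)-G_t(y,x')\prec1+|x-x'|^{1/2}+L|x-x'|/t.\label{eq:holder}
\end{gather}
With overwhelming probability, every minimizer across $[0,t]$ has displacement at most $L$ in absolute value.
\end{prop}

\begin{proof}
Lift the forcing periodically to $\RR$. For $l\in\mathbb Z$, let $\gamma_l$ be the best path from $(0,lL/10)$ to $(t,lL/10)$ inside the open strip of width $L$ centered at $lL/10$. The forcing in this strip is an ordinary Poisson process. By Proposition~\ref{prop:line}(2), with overwhelming probability each $\gamma_l$ is unique and stays within $L/100$ of the center of its strip.

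We claim that a minimizer for the lifted forcing, with endpoints in $[-L/100,L/100]$, stays between $\gamma_{-1}$ and $\gamma_1$. Suppose that it passes strictly to the right of some $\gamma_l$ with $l\ge1$, and take the largest such $l$. An excursion to the right of $\gamma_l$ does not pass $\gamma_{l+1}$, so it stays in the $l$th strip. Splicing it into $\gamma_l$ contradicts the uniqueness of $\gamma_l$. The left side is symmetric.

For these endpoints, the lifted problem can thus be coupled to agree with the problem on the line, with overwhelming probability. The lifted forcing is also invariant in law under shears. So the lifted version of $\widehat G_t$ is within $\prec t^{1/3}$ of $c_t$ for all pairs of endpoints at distance at most $2L^2$. It also satisfies Proposition~\ref{prop:line}(1) there, for increments of size at most $L$.

Now $G_t(y,x)$ is the maximum over lifts of the endpoints. By Lemma~\ref{lem:energy}, only displacements of size at most $L^2$ matter. A displacement larger than $L$ loses at least $3L^2/8t$ in the quadratic term against the shortest one, and this exceeds $t^{1/3}$ by a power of $L$. All three claims follow.
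\end{proof}

\begin{cor}\label{cor:long}
Suppose that $T\ge L^{3/2}$. Simultaneously for all endpoints,
\[
G_T(y,x)-G_T(y',x')\prec1+|x-x'|^{1/2}+|y-y'|^{1/2},
\]
and in particular $O_T\prec L^{1/2}$. If also $T\le2L^{3/2}$, then $F_T$ is within $\prec L^{1/2}$ of a constant, and all minimizers across $[0,T]$ have displacement $\prec L$. These bounds also hold in $L^2(\PP)$.
\end{cor}

\begin{proof}
For the first claim, apply \eqref{eq:holder} to the last $L^{3/2-\eps}$ units of time, and its time reversal to the first $L^{3/2-\eps}$ units. For the second, cut $[0,T]$ into $O(L^\eps)$ equal intervals and apply Proposition~\ref{prop:short} to each. In both cases $\eps$ is arbitrary.
\end{proof}

\section{Disjoint minimizers}\label{sec:bk}

\begin{defn}
A time interval is \emph{coalescent} for $\theta$ if any two minimizers for $\theta$ across it, with arbitrary endpoints, share a forcing point.
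\end{defn}

An interval that contains a coalescent interval is coalescent. If $[0,T]$ is coalescent, then exchanging minimizers at a common point gives $G_T(y,x)+G_T(y',x')\le G_T(y,x')+G_T(y',x)$. Interchanging $x$ and $x'$ shows that
\begin{equation}\label{eq:rank}
G_T(y,x)+G_T(y',x')=G_T(y,x')+G_T(y',x)\qquad\text{for all }x,x',y,y'.
\end{equation}
Equivalently, $G_T$ is a function of $y$ plus a function of $x$. This implies that all solutions agree at time $T$. The converse is seen by taking $h_0=-K|\cdot-y|$ with $K$ large.

Let $\mathsf E_T(B)$ be the event that any two paths on $[0,T]$ with values at least $F_T-B$ share a forcing point. If $\mathsf E_T(B)$ occurs and $O_T\le B$, then $[0,T]$ is coalescent.

\begin{lem}\label{lem:bk}
For all $r$ and $B\ge0$, we have $\PP(F_T>r+B)\le\PP(F_T>r)^2+\PP(\mathsf E_T(B))$.
\end{lem}

\begin{proof}
If $F_T>r+B$ and $\mathsf E_T(B)$ fails, then the increasing event $\{F_T>r\}$ is realized by two disjoint sets of forcing points. Apply the van den Berg--Kesten inequality.
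\end{proof}

We first deduce a crude polynomial bound, which is needed in the proof of the sharp one.

\begin{prop}\label{prop:crude}
The interval $[0,L^5]$ is coalescent with overwhelming probability.
\end{prop}

\begin{proof}
Let $T=L^4$. Add to $\mu$ an independent Poisson process of intensity $\rho=L^{-13/5}$ on $[0,T]\times\TT_L$. The chi-squared divergence between the new and old laws is $\exp(\rho^2TL)-1$, which tends to $0$.

On $\good$, a path attaining $F_T$ has a straight piece of duration $1/M$, free of forcing points, in each unit time interval. A new point in the middle third of that piece, within distance $1/M$ of the path, can be collected at cost less than $1/2$. These modifications do not interfere with each other. As $\rho T/M^2\gg L$, the new points raise $F_T$ by more than $L$ with probability tending to $1$.

Hence $\PP(F_T>r+L)\ge\frac12-o(1)$ when $r$ is a median of $F_T$. Lemma~\ref{lem:bk} gives $\PP(\mathsf E_T(L))\ge\frac14-o(1)$. By Corollary~\ref{cor:long}, $[0,T]$ is coalescent with probability at least $1/5$. The interval $[0,L^5]$ contains $\lfloor L\rfloor$ independent copies of it.
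\end{proof}

\section{Lower bounds on fluctuations}\label{sec:lower}

In this section we prove \eqref{eq:hdiff}. Until its proof, $h$ denotes the height with $h_0=0$.

\subsection{Close competitors are rare}

\begin{lem}\label{lem:tie}
Let $I$ be an arc made of three consecutive arcs $I_1,I_0,I_2$, ordered from left to right, with $|I_0|=r\ge4$. Let $J_1\subset I_1$ and $J_2\subset I_2$ be compact, let $g$ be a deterministic continuous function, and let $\eta\ge1$. With $f=h(L^5,\cdot)+g$,
\[
\PP\Big(\big|\max_{J_2}f-\max_{J_1}f\big|\le\eta\Big)\prec\frac{\eta}{\sqrt r}+\frac{|I|}{L}.
\]
\end{lem}

\begin{proof}
By approximation we may assume that $J_1$ and $J_2$ are finite. We take them as targets $1$ and $2$, with rewards $g$, so that $\Delta=m_2-m_1$ is the difference in question. Let target $0$ be a point $x\in I_0$ at distance at least $1$ from the ends of $I_0$.

We first bound the probability of a fork with the wrong sign. For $z\in\RR$, lift the minimizer with free starting point so that it ends at $(L^5,z)$, and let $\xi(z)$ be its starting point. By uniqueness $\xi$ is nondecreasing, and by translation invariance $\EE[\xi(b)-\xi(a)]=b-a$. Lift $I$ to an interval $[a,b]$. On $\mathsf F^-_{02}$, the minimizer to $x$ shares its beginning with the minimizer to $z-L$, for some $z\in J_2$. In other words, a global shock lies between $x$ and $z$. It follows that $\xi(b)-\xi(a)\ge L$, and the same is true on $\mathsf F^-_{10}$. Markov's inequality gives
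\begin{equation}\label{eq:wrong}
\PP(\mathsf F^-_{10})+\PP(\mathsf F^-_{02})\le2|I|/L .
\end{equation}

Now apply Lemma~\ref{lem:ibp} with $\psi(z)=\tanh(z/\eta)$. We have $0\le\eta K_i\le\min(A_0,A_i)$. If $|\Delta|\le\eta$, we also have $\eta K_2\ge c\min(A_0,A_2)$, where $c\in(0,1)$ is an absolute constant. Therefore
\[
\eta\,\EE[\psi(\Delta)\,\partial_xh(L^5,x)]\ge c\,\EE\big[\cW^+_{02}+\cW^-_{02};|\Delta|\le\eta\big]-2\,\EE\cW^-_{02}-\EE\cW^-_{10}.
\]
By Proposition~\ref{prop:crude}, the minimizers to targets $0$ and $2$ have a fork with overwhelming probability. So Proposition~\ref{prop:fork} and \eqref{eq:wrong} bound the right side from below by
\[
cL^{-\eps}\,\PP(|\Delta|\le\eta)-CL^\eps|I|/L .
\]
Integrate over the allowed values of $x$, which form an arc $[x_1,x_2]$ of length $r-2$. Since $\Delta$ does not depend on $x$, the left side becomes $\eta\,\EE[\psi(\Delta)(h(L^5,x_2)-h(L^5,x_1))]$. This is $\prec\eta\sqrt r$ by Corollary~\ref{cor:long}, and the lemma follows.
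\end{proof}

Divide the circle into $N$ closed \emph{cells} of length $r=L/N\ge4$, where $N$ is a power of two. For $s<T$, let $\mathcal N_s(\eta)$ be the number of cells visited at time $s$ by paths on $[0,T]$ whose value is at least $F_T-\eta$.

\begin{prop}\label{prop:count}
If $L^5\le s<T$ and $\eta\ge1$, then $\EE\,\mathcal N_s(\eta)\prec1+L\eta r^{-3/2}$.
\end{prop}

\begin{proof}
We are counting the cells on which $f=h(s,\cdot)+g$ comes within $\eta$ of its maximum, where $g(y)=\max_xG(s,y;T,x)$. The function $g$ is independent of $h(s,\cdot)$, and we condition on it. By Proposition~\ref{prop:crude}, with overwhelming probability $h(s,\cdot)$ agrees up to a constant with the height started from zero at time $s-L^5$. So Lemma~\ref{lem:tie} applies to $f$.

Arrange the even-numbered cells, in order, as the leaves of a complete binary tree. At an internal node, let $J_1$ and $J_2$ be the unions of the cells below its two children. Let $I_0$ be the odd cell between them, and let $I$ be the arc that they span. If $n$ leaves are counted in $\mathcal N_s(\eta)$, then at least $n-1$ nodes have a counted leaf below each child. At each such node $|\max_{J_2}f-\max_{J_1}f|\le\eta$.

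There are fewer than $N$ nodes, and the sum of $|I|/L$ over them is at most $\log_2N$. Summing Lemma~\ref{lem:tie} over the nodes gives $\EE n\prec1+N\eta/\sqrt r$. The odd cells are treated in the same way.
\end{proof}

\subsection{The effect of resampling a time interval}

Let $t=L^{3/2}$ and $T\ge3L^5$. A \emph{block} is an interval $[s-t,s+t]$ contained in $[T/3,2T/3]$. Let $\mathcal O$ be the $\sigma$-algebra generated by the forcing outside a given block, and write $F=F_T$.

\begin{prop}\label{prop:influence}
For every $\eps>0$ and all large $L$, we have $\sigma^2:=\EE\Var(F\mid\mathcal O)\ge L^{1-\eps}$.
\end{prop}

\begin{proof}
For a path $X$, lifted to $\RR$, put $\zeta(X)=X(s)-\frac12(X(s-t)+X(s+t))$. Define
\[
\widehat F(b)=\max_X\Big[\cV[X]+\frac{2b\,\zeta(X)-b^2}{t}\Big].
\]
This is the value of $F$ after every forcing point at time $s'$ has been moved by $-b(1-|s'-s|/t)_+$. So given $\mathcal O$ it has the same law as $F=\widehat F(0)$.

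Fix a small $\alpha>0$. Let $n$ be a power of two comparable to $L^{4\alpha}$, and use cells of length $r=L/n^4$. Suppose that $\sigma^2\le r^4/(10nt^2)$. By Chebyshev's inequality, with probability at least $1/2$ we have
\begin{equation}\label{eq:flat}
\big|\widehat F(lr)-\EE[F\mid\mathcal O]\big|\le r^2/t\qquad\text{for all integers }-1\le l\le n+1.
\end{equation}

Assume \eqref{eq:flat}. For $0\le l\le n$, let $X_l$ attain $\widehat F(lr)$, and put $\zeta_l=\zeta(X_l)$. Using $X_l$ as a competitor gives
\[
\widehat F((l\pm1)r)\ge\widehat F(lr)\pm2r(\zeta_l-lr)/t-r^2/t .
\]
Hence $|\zeta_l-lr|\le3r/2$. It follows that
\[
\cV[X_l]=\widehat F(lr)+\frac{l^2r^2-2lr\zeta_l}{t}\ge F-\eta,\qquad\text{where }\eta=6n^2r^2/t .
\]

Suppose that $X_l$ and $X_{l'}$ visit the same three cells at the times $s-t$, $s$ and $s+t$. Then $\zeta_l-\zeta_{l'}$ is within $2r$ of a multiple of $L/2$. As $nr\ll L$, that multiple is zero, and so $|l-l'|\le5$. Thus the paths visit at least $n/6$ different triples of cells. At one of the three times they visit at least $(n/6)^{1/3}$ different cells.

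On the other hand, $L\eta r^{-3/2}=6$. Proposition~\ref{prop:count} therefore gives $\frac12(n/6)^{1/3}\le L^\alpha$ for large $L$, which is false. We conclude that $\sigma^2\ge r^4/(10nt^2)=L/(10n^{17})$. Since $\alpha$ is arbitrary, the proof is complete.
\end{proof}

\subsection{From resampling to the variance}

The Efron--Stein inequality bounds a variance from above by a sum of resampling effects. We need the opposite direction. It holds here, up to small powers of $L$, because $F$ is increasing and depends on a block mainly through a small number of increasing quantities.

\begin{prop}\label{prop:var}
For every $\eps>0$, all large $L$ and all $T\ge3L^5$, we have $\Var F_T\ge TL^{-1/2-\eps}$.
\end{prop}

\begin{proof}
Fix a block and a small $\alpha>0$. Use cells $C_1,\dots,C_N$, with $N$ comparable to $L^{2\alpha}$. Let $g(x)=\max_zG(s+t,x;T,z)$, and define
\begin{gather*}
g_{kl}=\max_{y\in C_k,\;x\in C_l}G(s-t,y;s+t,x),\qquad S=\sum_{k,l}g_{kl},\\
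F'=\max_{k,l}\Big[\max_{C_k}h(s-t,\cdot)+g_{kl}+\max_{C_l}g\Big].
\end{gather*}
The difference $F'-F$ is bounded by the oscillations of $h(s-t,\cdot)$ and $g$ on cells. So Corollary~\ref{cor:long} gives $\|F'-F\|_2\prec L^{1/2-\alpha}$. Since $\sigma^2\ge L^{1-\alpha}$ by Proposition~\ref{prop:influence}, we have $\|F'-F\|_2\le\sigma/2$ for large $L$. Corollary~\ref{cor:long} also gives $\Var S\le L^{1+9\alpha}$.

Adding forcing points to the block raises each $g_{kl}$, and it raises $F'$ by at most the largest of these increments. Thus $S-F'$ is an increasing function of the forcing in the block. So is $F$. The Harris inequality gives $\Cov(F,S-F'\mid\mathcal O)\ge0$. As $S$ is independent of $\mathcal O$,
\[
\Cov(F,S)=\EE\Cov(F,S\mid\mathcal O)\ge\EE\Cov(F,F'\mid\mathcal O)\ge\sigma^2-\sigma\|F'-F\|_2\ge\sigma^2/2 .
\]
Hence $\Cov(F,S)^2/\Var S\ge L^{1-11\alpha}/4$.

There are at least $T/(7t)$ disjoint blocks, and their variables $S$ are independent. By Bessel's inequality, $\Var F$ is at least the sum of $\Cov(F,S)^2/\Var S$ over these blocks. This proves the proposition.\end{proof}

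\begin{proof}[Proof of \eqref{eq:hdiff}]
Let $T\ge L^{3/2}$, and cut $[0,nT]$ into $n$ intervals of length $T$. Resampling one of them changes $F_{nT}$ by at most $|F_T-F_T^*|+O_T+O_T^*$, where a star denotes an independent copy. By the Efron--Stein inequality and Corollary~\ref{cor:long}, for every $\alpha>0$ and large $L$,
\[
\Var F_{nT}\le Cn\,(\Var F_T+L^{1+\alpha}).
\]
We use this in two ways. Taking $T\le2L^{3/2}$ gives $\Var F_{T'}\prec T'L^{-1/2}$ for all $T'\ge L^{3/2}$. Taking $n$ large and applying Proposition~\ref{prop:var} gives
\begin{equation}\label{eq:varF}
\Var F_T\ge cTL^{-1/2-\alpha}-L^{1+\alpha}\qquad\text{for all }T\ge L^{3/2}.
\end{equation}
Finally, for any $h_0$ we have $|h(T,x)-\max h_0-F_T|\le O_T$. This is negligible when $T\ge L^{3/2+\eps}$.
\end{proof}

\section{Synchronization and the global shock}\label{sec:end}

\subsection{The synchronization time}

\begin{prop}\label{prop:coal}
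For every sufficiently small $\alpha>0$ and all large $L$, with probability at least $1-e^{-L^\alpha}$ the interval $[0,L^{3/2+6\alpha}]$ is coalescent for every $|\theta|\le e^{L^\alpha}$.
\end{prop}

\begin{proof}
Let $T=L^{3/2+\alpha}$, $B=L^{1/2+\alpha/10}$ and $p=\PP(\mathsf E_T(B))$.

\emph{Step 1.} We show that $p\ge L^{-3\alpha}$. Let $q(r)=\PP(F_T>r)$ and $\bar q=1-q$, and let $r_0$ be a median of $F_T$. Lemma~\ref{lem:bk} implies that
\[
q(r+B)\le\tfrac12q(r)+p\quad\text{for }r\ge r_0,\qquad \bar q(r)\le\tfrac23\big(\bar q(r+B)+p\big)\quad\text{for }r<r_0 .
\]
Iterating, we obtain $\PP(|F_T-r_0|>lB)\le C(2/3)^l+4p$. Cutting $[0,T]$ into $O(L^\alpha)$ intervals and using Corollary~\ref{cor:long}, we also have $F_T-r_0\prec L^{1/2+\alpha}$. Take $l=\lceil\log^2L\rceil$. With Remark~\ref{rem:crude}, these two bounds give
\[
\Var F_T\prec B^2+pL^{1+2\alpha}.
\]
If $p<L^{-3\alpha}$, then $\Var F_T\prec L^{1+\alpha/5}$. But \eqref{eq:varF}, applied with a smaller exponent, gives $\Var F_T\ge L^{1+\alpha/2}$. This is a contradiction.

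\emph{Step 2.} With probability at least $L^{-3\alpha}/2$, the event $\mathsf E_T(B)$ occurs, $O_T\le B/2$, and there are at most $2LT$ forcing points in $[0,T]$. Suppose that this happens, and let $|\theta|\le L^{-3}$. Comparison with a straight path shows that minimizers for $\theta$ have displacement $O(T\sqrt L)$, which is at most $L^3$. Now
\[
\cV_\theta[X]=\cV_0[X]+\theta\int X'-\theta^2T/2 .
\]
So every minimizer $X$ for $\theta$ has $\cV_0[X]\ge F_T-O_T-2\ge F_T-B$. Thus $[0,T]$ is coalescent for all $|\theta|\le L^{-3}$ at once.

\emph{Step 3.} The interval $[0,L^{3/2+6\alpha}]$ contains $\lfloor L^{5\alpha}\rfloor$ independent copies of $[0,T]$. By shearing, for each $\theta_0$ it is coalescent for all $|\theta-\theta_0|\le L^{-3}$ outside an event of probability $\exp(-L^{2\alpha}/4)$. A union bound over $O(L^3e^{L^\alpha})$ values of $\theta_0$ finishes the proof.
\end{proof}

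\begin{proof}[Proof of Theorem~\ref{thm:sync}]
Part (1) follows from Proposition~\ref{prop:coal} and \eqref{eq:rank}. Coupling with the stationary solution then gives the upper bound in part (3).

For the lower bounds, let $t=L^{3/2-\eps}$. Then $L^2/t=L^{1/2+\eps}$ exceeds $t^{1/3}$ by a power of $L$. By \eqref{eq:parabola}, with overwhelming probability
\[
G_t(0,0)+G_t(L/2,L/2)-G_t(0,L/2)-G_t(L/2,0)\ge L^2/(8t).
\]
So \eqref{eq:rank} fails, which proves (2).

Next take $h_0(y)=-|y|$. Each $y$ is at distance at least $L/4$ from either $0$ or $L/2$. So \eqref{eq:parabola} gives $h(t,0)-h(t,L/2)\ge L^{1/2+\eps}/64$ with overwhelming probability. Under the invariant measure, the oscillation of the height is $\prec L^{1/2}$ by Corollary~\ref{cor:long}. This proves the lower bound in (3).
\end{proof}

\subsection{Motion of the global shock}

\begin{proof}[Proof of \eqref{eq:sdiff}]
Let $Y$ be the displacement of the minimizer $X$ from $(0,0)$ to $(T,0)$. Almost surely, every other minimizer $\tilde X$ across $[0,T]$ has displacement within $2L$ of $Y$. Otherwise the lifted difference $\tilde X-X$ would take two different values in $L\mathbb Z$, and splicing $\tilde X$ into $X$ between those times would contradict uniqueness.

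The one-sided minimizer ending at $(T,0)$ is almost surely unique, by the existence of small-noise zones and uniqueness for finite paths. Therefore it meets no shock before time $T$. In particular it does not cross the global shock, and so
\[
|\mathsf s(0,T)-\mathsf s(0,0)-Y|\le3L .
\]
It suffices to estimate $\Var Y$.

For the upper bound, cut $[0,T]$ into intervals with lengths between $L^{3/2}$ and $2L^{3/2}$, and fix one of them. Up to an error of $6L$, the variable $Y$ is the sum of the analogous variables for that interval, for the times before it, and for the times after it. By Corollary~\ref{cor:long}, resampling the interval changes $Y$ by $\prec L$ in $L^2(\PP)$. The Efron--Stein inequality gives $\Var Y\prec TL^{1/2}$.

For the lower bound, cut $[0,T]$ into $n$ intervals with lengths between $3L^{3/2+\eps/2}$ and $6L^{3/2+\eps/2}$. Call an interval \emph{pinched} if its first and last thirds are coalescent. By Proposition~\ref{prop:coal}, each interval is pinched with probability $1-o(1)$. By uniqueness, all minimizers across a pinched interval pass through one point at its middle time.

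Let $b_1,\dots,b_{n-1}$ be independent and uniform on $\TT_L$. Rotate the forcing in the $l$th interval by $b_1+\dots+b_{l-1}$. This preserves the law of the forcing. Let $Y'$ be the displacement of the minimizer from $(0,0)$ to $(T,b_1+\dots+b_{n-1})$ in the rotated forcing. It is within $2L$ of a variable with the law of $Y$.

Condition on $\mu$, and suppose that intervals $l$ and $l+1$ are both pinched. Split $Y'$ into three terms at their middle times. The first term depends only on $b_1,\dots,b_{l-1}$, and the last only on $b_{l+1},\dots,b_{n-1}$. The middle term depends only on $b_l$, and modulo $L$ it equals $b_l$ plus a constant. A real random variable that is uniform modulo $L$ has variance at least $L^2/12$. So
\[
\Var\big(\EE[Y'\mid\mu,b_l]\,\big|\,\mu\big)\ge L^2/12 .
\]
Given $\mu$, the projections of $Y'$ onto the different $b_l$ are orthogonal after centering. Summing over $l$ gives $\Var Y'\ge(n-1)L^2/24\ge cTL^{1/2-\eps/2}$. The errors of size $O(L)$ are negligible because $T\ge L^{3/2+\eps}$.
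\end{proof}

\subsection{All real values of the mean}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The upper bound is the small-noise zone argument of \cite{Bak,Dun}. Suppose that a forcing point has no other forcing point within time $L^2$ of it. Then every minimizer across this zone, for every $\theta$, visits the point, because a detour costs at most $(L/2)^2/L^2<1$. A time interval of length $4L^2$ contains such a zone with probability at least $2L^3e^{-4L^3}$. So a zone occurs before time $e^{5L^3}$ with probability tending to $1$.

For the lower bound, let $T=e^{cL^3}$ with $c$ small. With probability tending to $1$, every subinterval of $[0,T]$ of length $L^2/1000$ contains at least $100$ forcing points. List the forcing points in $[0,T]$ as $(s_1,y_1),\dots,(s_n,y_n)$ in order of time. The times are almost surely rationally independent. By Kronecker's theorem, the vectors $(y_l-\theta s_l)_{l\le n}$, for $\theta\in\RR$, are dense in $\TT_L^n$. Also $G_T$ depends continuously on the spatial positions of the forcing points. So it is enough to show that \eqref{eq:rank} fails when $\theta=0$ and the positions alternate between $0$ and $L/2$.

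In that configuration, the two constant paths show that $G_T(0,0)+G_T(L/2,L/2)\ge n$. Consider a broken line from $0$ to $L/2$, or from $L/2$ to $0$. Let $0=l_0<\dots<l_{m+1}=n+1$ be the indices of its vertices, including the endpoints, and let $\kappa_j$ be the kinetic cost of its $j$th segment. Its value is
\[
m-\sum_{j=0}^m\kappa_j=\frac{n-1}2+\sum_{j=0}^m\Big(1-\frac{l_{j+1}-l_j}2-\kappa_j\Big).
\]
A segment whose ends have the same position contributes at most $0$ to the last sum, except that the first and last segments may contribute $1/2$ each. At least one segment changes position. If its duration is at most $L^2/1000$, then $\kappa_j\ge125$. Otherwise $l_{j+1}-l_j\ge99$. In both cases it contributes at most $-48$. Hence $G_T(0,L/2)+G_T(L/2,0)\le n-95$, and \eqref{eq:rank} fails.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104, 2026.
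\bibitem{BL} J. Baik and Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem{Bak} Y. Bakhtin. The Burgers equation with Poisson random forcing. \emph{Ann. Probab.} 41, 2013.
\bibitem{BCK} Y. Bakhtin, E. Cator and K. Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{BK18} Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018.
\bibitem{BecK} J. Bec and K. Khanin. Forced Burgers equation in an unbounded domain. \emph{J. Stat. Phys.} 113, 2003.
\bibitem{vdB} J. van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.} 33, 1996.
\bibitem{Cha} S. Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47, 2019.
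\bibitem{DEP} B. Dembin, D. Elboim and R. Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34, 2024.
\bibitem{DEM} B. Derrida, M. R. Evans and D. Mukamel. Exact diffusion constant for one-dimensional asymmetric exclusion models. \emph{J. Phys. A} 26, 1993.
\bibitem{Dun} A. Dunlap. Simultaneous global inviscid Burgers flows with periodic Poisson forcing. arXiv:2406.06896, 2024.
\bibitem{DGK} A. Dunlap, Y. Gu and T. Komorowski. Fluctuation exponents of the KPZ equation on a large torus. \emph{Comm. Pure Appl. Math.} 76, 2023.
\bibitem{EKMS} W. E, K. Khanin, A. Mazel and Ya. Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.
\bibitem{GK} Y. Gu and T. Komorowski. Effective diffusivities in periodic KPZ. \emph{Probab. Theory Related Fields}.
\bibitem{GQX} Y. Gu, J. Quastel and T. Xian. Height function covariance and point-to-line coalescence in the directed landscape. arXiv:2611.33444, 2026.
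\bibitem{GS} L.-H. Gwa and H. Spohn. Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation. \emph{Phys. Rev. A} 46, 1992.
\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{New} C. M. Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74, 1980.
\bibitem{SS} D. Schmid and A. Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896, 2022.
\bibitem{SVBO} U. Schulz, J. Villain, E. Br\'ezin and H. Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51, 1988.
\end{thebibliography}

\end{document}
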